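# The singular set of an instanton has codimension six

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Tian's codimension-six conjecture for stationary admissible $\Omega$-anti-self-dual instantons, for every smooth metric and every smooth closed form $\Omega$. We also prove that a limit of instantons, together with its bubbling locus, is smooth outside a closed set of codimension six. In particular, the singular set of a limit of $G_2$-instantons has dimension at most one, and that of a limit of $\mathrm{Spin}(7)$-instantons has dimension at most two.

## 1. Introduction

Let $(\mathcal X,g)$ be a smooth oriented Riemannian manifold of dimension $n\ge5$. Put $m=n-4$, and let $\Omega$ be a smooth closed $m$-form. Connections are unitary, and $\langle a,b\rangle=-\operatorname{tr}(ab)$. The operator $L=*(\Omega\wedge\cdot)$ on 2-forms is symmetric. A connection $A$ with curvature $F$ is an *$\Omega$-instanton* if
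$$(1+L)F=0.$$
This includes $G_2$-instantons, $\mathrm{Spin}(7)$-instantons and, on passing to the adjoint bundle, Hermitian Yang–Mills connections. Set
$$Q(v,w)=2\langle\iota_vF,\iota_wF\rangle,\qquad T=|F|^2g-Q,\qquad \mathsf c=\operatorname{tr}(F\wedge F).$$

Following Tian [Ti], $A$ is *admissible* if it is defined and smooth outside a closed set of locally finite $\mathcal H^m$ measure, and $F\in L^2_{\rm loc}$. It is *stationary* if $\int T:\nabla X=0$ for all compactly supported vector fields $X$. We write $\operatorname{Sing}A$ for the set of points across which $A$ does not extend smoothly in any gauge.

Tian conjectured that the singular set of an $\Omega$-instanton has codimension at least six [Ti, Conjecture 2]. Petrache [Pe] showed that the instanton equation is needed: there is an energy-minimizing connection on $B^5$ with a point singularity.

### Previous results

In the Kähler case the conjecture follows from Bando–Siu [BS], because the connection extends to a reflexive sheaf. In general, including the $G_2$ and $\mathrm{Spin}(7)$ cases, the best bound I know of is $\mathcal H^{n-4}(\operatorname{Sing}A)=0$. It is due to Tian and Tao–Tian [Ti, TT]; see [MR, CR] for other classes of weak connections. It does not exclude dimension $n-4$.

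For general stationary Yang–Mills connections, even the bound $n-5$ is an open problem [Li]. The analogous statement for stationary harmonic maps is false [JLY].

### New results

A set of negative dimension is understood to be empty.

**Theorem A.** *If $A$ is a stationary admissible $\Omega$-instanton, then $\dim_{\mathcal H}\operatorname{Sing}A\le n-6$.*

Now let $A_j$ be stationary admissible (for example, smooth) $\Omega$-instantons of fixed rank, with locally uniformly bounded energy. After passing to a subsequence, $|F_{A_j}|^2\mathrm{vol}\rightharpoonup\mu$. Moreover, $A_j$ converges smoothly modulo gauge to an instanton $A$ outside a closed set $\Sigma$ of locally finite $\mathcal H^m$ measure [Ti, TT]. Here $\Sigma$ is the set where $\mu$ has positive $m$-density. Write $\mu=|F_A|^2\mathrm{vol}+\nu$.

**Theorem B.** *There is a closed set $\mathcal Z\subset\Sigma$ with $\dim_{\mathcal H}\mathcal Z\le n-6$ such that:*

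1. *$A$ extends smoothly to $\mathcal X\setminus\mathcal Z$;*
2. *$\Sigma\setminus\mathcal Z$ is a smooth $m$-submanifold on which $\Omega$ restricts to the volume form;*
3. *$\nu=8\pi^2k\,\mathcal H^m\llcorner(\Sigma\setminus\mathcal Z)$, where $k$ is a locally constant positive integer.*

*Moreover, $A$ is stationary, and $\operatorname{tr}(F_A\wedge F_A)$ and $k[\Sigma\setminus\mathcal Z]$ are each closed currents on $\mathcal X$.*

The bound is sharp. Pull back the Fubini–Study connection on $\operatorname{End}T\mathbb{CP}^2$ to $(\mathbb C^3\setminus0)\times\mathbb R^{n-6}$.

**On stationarity.** In [Ti], stationarity of admissible instantons is deduced from the assertion that $\mathsf c$ is closed for every admissible Yang–Mills connection. Petrache's example has $d\mathsf c\ne0$, so I do not use that assertion. Stationarity is a hypothesis in Theorem A, and Theorem B proves it for every limit of smooth instantons. For general Yang–Mills connections it can be lost in the limit [HLW]. I do not decide whether non-stationary admissible instantons exist.

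### Method

At a singular point, a tangent cone may be a flat connection with all its energy concentrated on an $m$-plane. Dimension reduction gives no information about such points. We treat them by proving a unique continuation estimate for the width of the concentration. There are three main steps.

- The concentrated curvature is separated from the background by a tube whose volume is controlled by the second moment of the energy (§3).
- The moments of the energy in this tube satisfy the variational identities of a harmonic function, up to lower-order terms and errors of a higher power (§4).
- The resulting three-ball inequality (§6) is iterated by a barrier argument (§7).

The frequency function is Almgren's [Alm], in the smoothed form of De Lellis–Spadaro [DS]. Fitting an exact minimal surface at each scale, and using measure-valued blow-ups, have antecedents for stationary varifolds in [BDF, HS, OA]. Our final dimension reduction is similar to that of [OA]. No theorem from these five works is used.

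## 2. Preliminaries

We use two standard facts about stationary admissible Yang–Mills connections on small balls.

**Monotonicity** [Pr, Ti]. The quantity $e^{Cr^2}r^{-m}\int_{B_r(z)}|F|^2$ is nondecreasing. Its increment controls the integral of $r^{-m}|\iota_{\partial_r}F|^2$ over the corresponding annulus.

**Small-energy regularity** [TT]. If $r^{-m}\int_{B_r}|F|^2$ is sufficiently small, then $A$ extends smoothly to $B_{r/2}$, and
$$r^4\sup_{B_{r/2}}|F|^2\le Cr^{-m}\int_{B_r}|F|^2 .$$

Thus the density $\Theta(z)=\lim_{r\to0} r^{-m}\mu(B_r(z))$ exists and is upper semicontinuous. It is either $0$ or at least a constant $\theta_0>0$. For a single connection, $\operatorname{Sing}A=\{\Theta>0\}$, and this set is $\mathcal H^m$-null.

**Lemma 2.1.** *Where an instanton is smooth,*
$$(T:\nabla X)\,\mathrm{vol}=\mathsf c\wedge d\iota_X\Omega. \tag{2.1}$$

*Proof.* We have $d\iota_X\Omega=\nabla_X\Omega+B\cdot\Omega$, where $B=\nabla X$ acts on forms as a derivation. Differentiating $(1+L)F=0$ and pairing with $F$ gives $\mathsf c\wedge\nabla_X\Omega=0$. Applying $B$ to $\mathsf c\wedge\Omega=|F|^2\mathrm{vol}$ gives
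$$\mathsf c\wedge B\cdot\Omega=\big(|F|^2\operatorname{tr}B-2\langle B\cdot F,F\rangle\big)\mathrm{vol}=(T:B)\,\mathrm{vol}.\qquad\square$$

**Lemma 2.2.** *Let $K\subset\Sigma$, and suppose $\Theta|_K$ is continuous at $z\in K$. Let $z_i\in K$, $z_i\to z$ and $\lambda_i\to0$. Rescale $B_{\lambda_i}(z_i)$ to unit size. Pass to a subsequence so that the rescalings of $\mu$ converge to $\mu_\infty$, and those of $K\cap\bar B_{\lambda_i}(z_i)$ converge to $K_\infty$. Let $F_i$ be the rescaled curvatures of a diagonal sequence whose energy measures converge to $\mu_\infty$.*

*Then $\mu_\infty$ is nonzero and homogeneous of degree $m$. If $K_\infty$ spans at least $m-1$ dimensions, then $\mu_\infty=\theta\mathcal H^m\llcorner P$ for an $m$-plane $P$. In that case, for a suitable orientation, $F_i$ differs from its component in $\Lambda^-P^\perp$ by $o(1)$ in $L^2_{\rm loc}$.*

*Proof.* Monotonicity and continuity of $\Theta|_K$ give $\mu_\infty(B_r(a))=\Theta(z)r^m$ for all $r$ and all $a\in K_\infty$. Hence $\iota_{x-a}F_i\to0$ in $L^2_{\rm loc}$. Taking $a=0$ and testing stationarity with $\varphi(x)x$ gives
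$$\int(m\varphi+x\cdot\nabla\varphi)\,d\mu_\infty=0,$$
which is homogeneity. Subtraction gives $\iota_aF_i\to0$ for $a\in K_\infty$.

Under the spanning hypothesis, $F_i$ is therefore asymptotically a 2-form on a 5-dimensional subspace. There the equation gives $F_i=-*_5(\omega\wedge F_i)+o(1)$ for a constant 1-form $\omega$. Since $\mu_\infty\ne0$, we have $\omega\neq0$. Also $\iota_\omega F_i\to0$.

So $\iota_vF_i\to0$ for all $v$ in an $m$-plane $P$. The equation then forces $\Omega(P)=\pm1$ and asymptotic anti-self-duality. Testing stationarity with $\varphi v$ shows that $\mu_\infty$ is invariant under translations in $P$. Homogeneity now gives $\mu_\infty=\theta\mathcal H^m\llcorner P$. $\square$

**Proposition 2.3.** *An admissible instanton is stationary if and only if $d\mathsf c=0$ as a distribution.*

*Proof.* Closedness implies stationarity by (2.1). Conversely, suppose $A$ is stationary and $\Gamma=\operatorname{spt}d\mathsf c$ is nonempty. By Baire's theorem, $\Theta|_\Gamma$ has a point of continuity $z$. Work in a chart at $z$.

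If the boundary of an affine 5-simplex $\Delta$ misses $\operatorname{Sing}A$, its *flux* $\int_{\partial\Delta}\mathsf c$ lies in $8\pi^2\mathbb Z$. This applies to almost every translate of any simplex. The flux is zero if, in addition, $\Delta$ misses $\Gamma$.

Choose six vertices independently and uniformly in $B_r(x)$. We claim that the probability of nonzero flux tends to zero as $(x,r)\to(z,0)$. After doubling the radius, it suffices to consider sequences with $x\in\Gamma$. Apply Lemma 2.2 with $K=\Gamma$. If $K_\infty$ spans at most $n-6$ dimensions, almost every simplex misses it, and the claim follows.

Otherwise $\mathsf c_i-|F_i|^2\mathrm{vol}_{P^\perp}\to0$ in $L^1_{\rm loc}$. For a 4-plane $\Pi$ complementary to $P$ and a cutoff $\zeta$ on $\Pi$, put
$$E_i(x)=\int_\Pi\zeta(y)|F_i|^2(x+y)\,dy,\qquad x\in P.$$
Stationarity gives $\nabla E_i=\operatorname{div}a_i+b_i$ with $a_i,b_i\to0$ in $L^1_{\rm loc}$. Allard's strong constancy lemma [All] says that nonnegative, weakly convergent functions with this property converge to a constant in $L^1_{\rm loc}$.

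Also $|F_i|^2\to0$ in $L^1_{\rm loc}$ off $P$. Hence, for generic $\Delta$, the flux of $\Delta+w$ converges locally in measure in $w$ to $\theta$ times the intersection number of $\partial\Delta+w$ with $P$. That number is zero. Integrality of the flux proves the claim.

Now take a small simplex near $z$ whose boundary misses $\operatorname{Sing}A$. Subdivide it into simplices of diameter at most $r$, with vertex degrees bounded independently of $r$. Move each vertex independently and uniformly within distance $r$. For each small simplex, nonzero flux has small probability and is independent of all but boundedly many of the other such events.

By the Lovász local lemma [EL], with positive probability all these fluxes vanish. For small $r$ their sum is the original flux, which is therefore zero. Mollifying $\mathsf c$ now shows that $d\mathsf c=0$ near $z$, a contradiction. $\square$

## 3. The excess and the tube

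We work in a compact subset of $\mathcal X$. The *data* are $g$, $\Omega$, the rank and the local energy bound. A small radius $R$, depending on the data, will be fixed in §7.

For a point $z$ and large $t$, rescale the metric to $e^{2t}g$ and the form to $e^{mt}\Omega$. A *model at $(z,t)$* is the graph $M$, in some normal coordinates at $z$, of a map $f:B_1^m\to\mathbb R^4$ such that
$$|f(0)|\le1,\qquad Df(0)=0,\qquad |D^kf|\le1\quad(2\le k\le10),$$
and $M$ is minimal in $B_R$. By the implicit function theorem, every plane through the origin is a limit of models as $t\to\infty$.

For a stationary admissible instanton define, in the rescaled metric,
$$V_z(t)=\inf_M\int_{B_R\cap\{|F|>1\}}\operatorname{dist}(\cdot,M)^2|F|^2. \tag{3.1}$$

### Conventions for §§3–6

We work at one such scale, with parameters
$$\varepsilon\to0,\qquad \sigma=\exp(-|\log\varepsilon|^{9/10}).$$

- $O^*(\varepsilon^a)$ denotes a quantity bounded by $C_\delta\varepsilon^{a-\delta}$ for every $\delta>0$. Every fixed power of $\sigma^{-1}$ is $O^*(1)$.
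- A tensor is *tame* if each of its $C^k$ norms is $O^*(1)$.
- $\gamma>0$ depends only on $n$ and may be decreased finitely many times. An error is *negligible* if it is at most $\varepsilon^{2+\gamma}$.
- The *interior* is $B_{R-k\sigma}$, where $k$ is increased finitely many times. Estimates are asserted, and test objects are supported, over the interior.

By interpolation, a tame tensor that is $O^*(\varepsilon^a)$ in $L^1$ is $O^*(\varepsilon^a)$ in every $C^k$. Constants written $C$ or $O(\cdot)$ in §§3–4 depend only on the data, and not on $R$. The required smallness of $\varepsilon$ may depend on $R$.

Let $M$ be a model, or a perturbation of one by $O^*(\varepsilon)$ in $C^{10}$ that is minimal in the interior. Elliptic estimates make its geometry tame. Write $|y|=\operatorname{dist}(\cdot,M)$ and assume
$$\int_{B_R\cap\{|F|>1\}}|y|^2|F|^2=O^*(\varepsilon^2),\qquad \int_{B_s}|F|^2\ge\tfrac12\theta_0s^m\quad(\varepsilon\le s\le R). \tag{H}$$

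Taking $s=\varepsilon^{1/n}$ shows that the origin is within $2\varepsilon^{1/n}$ of $M$. The same holds for any point of $B_{R/2}$ with this lower energy bound. We use Fermi coordinates $(x,y)$ along $M$, the projection $\pi(x,y)=x$, and $Y=\nabla|y|^2/2$. Functions on $M$ are extended using $\pi$.

**Lemma 3.1 (the tube).** *There is a 1-Lipschitz function $\rho$ on $M$, with $\varepsilon\le\rho\le\varepsilon^\gamma$, such that where $|y|\ge\rho(x)$ the connection is smooth and*
$$|F|\le1+C\sigma+C(\rho/|y|)^{1/4}. \tag{3.2}$$
*Fix $\Lambda\ge1$ so that $|F|\le2$ for $|y|\ge\Lambda\rho$. Let $\chi=\chi_0(|y|/\Lambda\rho)$, where $\chi_0$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $\int_M\rho^4=O^*(\varepsilon^2)$. For $\varphi\ge0$ with Lipschitz norm $O^*(1)$,*
$$\int_M\varphi\rho^4\le C\int\chi\varphi|y|^2|F|^2+\text{negligible}. \tag{3.3}$$

*Proof.* **Step 1: the radius.** Let $\mathfrak n$ be the measure $|y|^2|F|^2\mathrm{vol}$ restricted to $B_R\cap\{|F|>2\}$. Define
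$$\rho(x)=\inf\{\rho\ge\varepsilon:\ \mathfrak n(B_s(x))\le\rho(s+\rho)^{n-1}\text{ for all }s>0\}.$$
If the condition holds for $(x,\rho)$, it holds for $(x',\rho+|x-x'|)$. Thus $\rho$ is 1-Lipschitz. By (H), $\rho\le\varepsilon^\gamma$.

If $\rho(x)>2\varepsilon$, there is $s(x)\ge\rho(x)/2$ with
$$\mathfrak n(B_{s(x)}(x))>\tfrac12\rho(x)s(x)^{n-1}.$$
In particular $s(x)\le\varepsilon^\gamma$. Given $E\subset M$ and $l\ge0$, consider those points of $E$ with $2^l\le2s(x)/\rho(x)<2^{l+1}$. Vitali's lemma selects disjoint balls $B_{s_i}(x_i)$ such that each of these points lies in some $B_{5s_i}(x_i)$ with $s(x)\le2s_i$. The integral of $\rho^4$ over these points is at most
$$C2^{-4l}\sum_i s_i^n\le C2^{-3l}\sum_i\mathfrak n(B_{s_i}(x_i)).$$
Summing over $l$ gives
$$\int_E\rho^4\le C\,\mathfrak n\big(\{\operatorname{dist}(\cdot,E)\le\varepsilon^\gamma\}\big)+C\varepsilon^4. \tag{3.4}$$
Once (3.2) is known, $\mathfrak n\le\chi|y|^2|F|^2\mathrm{vol}$ in the interior. Applying (3.4) to the superlevel sets of $\varphi$ then gives (3.3).

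**Step 2: gauges.** Fix $p$ with $|y(p)|\ge\rho:=\rho(\pi p)$. Put
$$b=\min(|y(p)|,\sigma^2),\qquad a_s=s+(\rho/s)^{1/2}.$$
For $b/8\le s\le\sigma^2$ and any fixed $C'$, we have
$$s^{-m-2}\int_{B_{C's}(p)}\min(|y|,s)^2|F|^2\le Cs^2a_s^2\ll1. \tag{3.5}$$
Indeed, the set $\{|F|\le2\}$ contributes $Cs^4$. The rest is bounded by the definition of $\rho$, or directly by (H) if $|y(p)|>\sigma^2$.

For $s\le s_0:=\sigma^2/16$, put $\delta_s=a_s$ if $s\ge b/8$, and $\delta_s=(s/b)a_b$ otherwise. Rescale $B_{2s}(p)$ to $B_2$. We claim that there is a gauge in which $F=dA+A\wedge A$ as distributions on $B_2$, and
$$\|A\|_{L^2}^2+s\|F\|_{L^1}\le Cs^2\delta_s. \tag{3.6}$$

Small-energy regularity and (3.5) show that $A$ is smooth on $B_{b/4}(p)$, with $|F|\le Ca_b/b$ before rescaling. For $s<b/8$, the radial gauge at $p$ therefore gives (3.6).

For $s\ge b/8$, the ball $B_2$ lies in a rescaled Fermi cylinder $\{|x|\le C_2,\ |y|\le C_2\}$, with $C_2$ fixed. On the shell $|y|=C_2$, small-energy regularity gives $|F|\le Csa_s$.

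A connection on $S^3$ with small curvature has a gauge with $|A|\le C\sup|F|$ [U1]. Extend this gauge over the shell by parallel transport along rays in $x$. Then extend it inward along rays in $y$. For unit $\omega\in\mathbb R^4$ this gives
$$|A|(x,r\omega)\le\frac Cr\Big(sa_s+\int_r^{C_2}r'|F|(x,r'\omega)\,dr'\Big).$$
Hardy's inequality $\int r(\int_r^\infty f)^2dr\le\int r^3f^2dr$ and (3.5) yield $\|A\|_{L^2}^2\le Cs^2a_s^2$. Since $|y|^{-1}\in L^2$, we also have $\|F\|_{L^1}\le Csa_s$.

This gauge is smooth outside the union of $M$ and the normal segments joining $\operatorname{Sing}A$ to $M$. That closed set has dimension at most $n-3$, hence zero $W^{1,2}$-capacity. Since $A\in L^2$, the identity $F=dA+A\wedge A$ extends across it. This proves the claim.

**Step 3: iteration.** Use normal coordinates at $p$, and let $\bar L$ be the constant-coefficient operator $L(p)$. By (3.6), the form $E=(1+\bar L)dA$ satisfies $\|E\|_{L^1(B_2)}\le Cs^2\delta_s$. For the Euclidean metric, $d^*\bar L\,dA=0$. Hence
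$$F_0=dA-dd^*\Delta^{-1}(1_{B_2}E)$$
is closed and coclosed in $B_2$. The weak $(1,1)$ Calderón–Zygmund inequality gives
$$\|F-F_0\|_{L^{1,\infty}(B_1)}\le Cs^2\delta_s.$$

There is $\kappa\in[\frac12,1)$ such that $|F_0|^\kappa$ is subharmonic for every closed and coclosed $F_0$. This is the refined Kato inequality of Stein–Weiss [SW].

Let $\mathfrak m(s)$ be the Euclidean mean of $|F|^\kappa$ over $B_s(p)$, before rescaling by $s$. Since $L^{1,\infty}(B_1)\subset L^\kappa(B_1)$ and $|\cdot|^\kappa$ is subadditive,
$$\mathfrak m(s/2)\le\mathfrak m(s)+C\delta_s^\kappa.$$
By (H), $\int_{\{|F|>1\}}|F|=O^*(\varepsilon)$, so $\mathfrak m(s_0)\le1+C\sigma$. Summing over dyadic scales gives $|F(p)|^\kappa\le1+C\sigma+C(\rho/b)^{1/4}$. This implies (3.2). $\square$

Orient $M$ so that $\Omega(TM)\ge0$ at the point nearest the origin. This also orients the fibres of $\pi$.

**Lemma 3.2.** *There is $q_0\in8\pi^2\mathbb Z$ such that, for almost every $x$,*
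$$q(x):=\int_{\pi^{-1}(x)}\chi\mathsf c=q_0+O(\rho(x)^4).$$
*If $\beta$ is a smooth $(m-1)$-form supported over the interior, then*
$$\Big|\int\chi\,\mathsf c\wedge d\beta\Big|\le C\int_M\rho^4\sup_{\pi^{-1}(x)\cap\operatorname{spt}\chi}|d\beta|. \tag{3.7}$$

*Proof.* Almost every fibre misses $\operatorname{Sing}A$. On its sphere $|y|=\Lambda\rho$ there is a gauge with $|A|\le C\rho$. The Chern–Simons formula gives $q(x)\in8\pi^2\mathbb Z+O(\rho^4)$. Testing $d\mathsf c=0$ against $\chi$ times forms pulled back from $M$ shows that $q$ has bounded distributional gradient. So the integer is constant.

The radial homotopy formula gives $d\beta=\pi^*(d\beta|_M)+d\beta'$, with $|\beta'|\le C|y|\sup|d\beta|$. The first term contributes $\int_M(q-q_0)\,d\beta$. The second contributes $\pm\int d\chi\wedge\mathsf c\wedge\beta'$. On the support of $d\chi$ we have $|\mathsf c|\le C$ and $|d\chi|\le C/\rho$, which proves (3.7). $\square$

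By (2.1), the estimate (3.7) also bounds $|\int\chi\,T:\nabla X|$, with $|X|+|\nabla X|$ in place of $|d\beta|$. We call this *truncated stationarity*.

## 4. Identities for the moments

Let $\mathsf V=\ker d\pi$ and $\mathsf H=\mathsf V^\perp$ be the vertical and horizontal spaces. Tangent vectors of $M$ are identified with their horizontal lifts. Define tensor-valued measures on $M$ by
$$h=\pi_*(\chi Q(Y,Y)),\qquad J(v)=-\pi_*(\chi Q(Y,v)),\qquad S(v,w)=\pi_*(\chi Q(v,w)).$$
Since $Q\ge0$,
$$a^2h-2aJ(v)+S(v,v)\ge0\qquad\text{for all }a,v. \tag{I0}$$

The first moment is the normal field $\mathfrak b=\pi_*(\chi\,y|F|^2)$. We call $M$ *centred* if, for some fixed $k$ and all normal test fields $\xi$,
$$\Big|\int\langle\mathfrak b,\xi\rangle\Big|\le O^*(\varepsilon^2)\|\xi\|_{C^k}.$$

**Proposition 4.1.** *For tame test functions $\varphi$ and tame tangent test fields $Z$, the following hold up to negligible errors:*
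$$\int h\operatorname{div}Z+2J(Z)=0, \tag{I1}$$
$$\Big|\int\varphi\operatorname{tr}S+J(\nabla\varphi)\Big|\le C\int|\varphi|h, \tag{I2}$$
$$\Big|\int\tfrac12\operatorname{tr}S\,\operatorname{div}Z-S:\nabla Z\Big|\le C\int\big((|Z|+|\nabla Z|)h+|Z|\operatorname{tr}S\big). \tag{I3}$$
*If $M$ is centred, $v$ is a tame unit tangent field, $\varphi\ge0$, and $\delta>0$ is fixed, then also*
$$\Big|\int\varphi J(v)\Big|\le\int\varphi\Big((C+\delta)h+\frac C\delta\big(\operatorname{tr}S-S(v,v)\big)\Big). \tag{I4}$$

*Proof.* **Step 1: algebra.** Write
$$F=F^-+F^++F_1+F_2,$$
where $F^\pm\in\Lambda^\pm\mathsf V$ and $F_k$ has $k$ horizontal legs. Write $\Omega=\sum_{k=0}^4\Omega_k$, where $\Omega_k$ has $k$ vertical legs, and let $L_k$ be the corresponding operators. Then $L_k$ pairs only 2-forms whose horizontal degrees add up to $k$. For small $R$, $\Omega_0=\omega_0\mathrm{vol}_{\mathsf H}$ with $\omega_0\ge-\frac12$. Put
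$$\mathfrak t=\operatorname{tr}_{\mathsf H}Q=2|F_1|^2+4|F_2|^2,\qquad \mathcal E=\mathfrak t+|y|^2|F|^2.$$

The instanton equation gives
$$(1+\omega_0)F^+=-(L_1F_1+L_2F_2)^+, \tag{4.1}$$
so $|F-F^-|^2\le C\mathfrak t$. For vertical $v,w$ we have
$$2\langle\iota_vF^-,\iota_wF^-\rangle=\langle v,w\rangle|F^-|^2. \tag{4.2}$$
Hence the mixed and vertical blocks of $T$ are $O(|F|\mathfrak t^{1/2})$. Since $\operatorname{tr}Q=4|F|^2$, we have exactly $\operatorname{tr}_{\mathsf V}T=\mathfrak t$.

**Step 2: (I1) and (I2).** The tensor $\nabla Y$ equals the vertical projection minus the shape operator in the direction $y$, up to $O(|y|^2)$. The shape operator is horizontal and trace-free. Therefore
$$T:\nabla(\varphi Y)=\varphi\mathfrak t-Q(Y,\nabla\varphi)+O\big(|\varphi|(|y|^2|F|^2+|y|\mathfrak t)\big). \tag{4.3}$$
Use truncated stationarity with $\varphi$ the square of a cutoff. Cauchy–Schwarz, (H) and Lemma 3.1 give
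$$\int\chi\mathcal E=O^*(\varepsilon^2). \tag{4.4}$$
Thus any integrand of size $O^*(1)|y|\mathcal E$ is negligible. In particular, $Q(Y,Y)$ and $|y|^2|F|^2$ are interchangeable. Now (4.3) and (3.3) give (I2).

By minimality, $\pi^*\mathrm{vol}_M=j\,\mathrm{vol}_{\mathsf H}$ with $j=1+O(|y|^2)$. For a horizontal lift $Z$,
$$\operatorname{tr}_{\mathsf H}\nabla Z=\operatorname{div}_MZ-Z\log j=\operatorname{div}_MZ+O(|y|^2|Z|).$$
The mixed and vertical blocks of $\mathcal L_Zg$ are tensorial in $Z$. They vanish on $M$, because $M$ is an integral manifold of $\mathsf H$ and the fibres are geodesic at $M$. Thus they are $O(|y||Z|)$, and
$$T:\nabla Z=|F|^2\operatorname{div}_MZ-Q:\nabla^MZ+O(|Z|\mathcal E)+O^*(1)|y|\mathcal E. \tag{4.5}$$
Truncated stationarity for $|y|^2Z$ gives (I1).

Also $\mathsf c\wedge\pi^*\mathrm{vol}_M=j(|F^-|^2-|F^+|^2)\mathrm{vol}$. Lemma 3.2 and (4.4) therefore give
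$$\big\|\pi_*(\chi|F|^2)-q_0\big\|_{L^1}=O^*(\varepsilon^2). \tag{4.6}$$
The lower bound in (H) at scale $\sigma$, and the upper energy bound, imply $8\pi^2\le q_0\le C$.

**Step 3: $M$ is almost calibrated.** Let $\mathcal D=(1+L)|_{\Lambda^-\mathsf V}$. We claim that, in every $C^k$ norm,
$$\mathcal D|_M=O^*(\varepsilon). \tag{4.7}$$
Put $E(x)=\int_{\pi^{-1}(x)}\chi\mathcal E$. The equation gives $|\mathcal D(x)F^-|^2\le C\mathcal E$. Let $\omega\in\Lambda^-\mathsf V_x$ be a unit singular vector for the largest singular value of $\mathcal D(x)$, extended along the fibre. Then
$$|\mathcal D(x)|^2\int_{\pi^{-1}(x)}\chi|\langle F,\omega\rangle|^2\le CE(x).$$
We show that the integral on the left is bounded below whenever $E(x)$ and $\varepsilon$ are small, for almost every $x$.

Otherwise there is a sequence of smooth fibres on which $F^+$ and $\langle F,\omega\rangle$ tend to zero in $L^2$. Consider their balls of radius $\sigma^2$. By Lemmas 3.1 and 3.2, their energies are $q_0+o(1)$, concentrated in $|y|\le2\Lambda\rho$.

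Rescale a smallest ball carrying a fixed small energy to unit size. The domains then exhaust $\mathbb R^4$. In Coulomb gauges on unit balls [U2],
$$(d^*+d^+)A=-(A\wedge A)^++o(1)\quad\text{in }L^2.$$
The $L^4$ norms of the connection forms are small, so the elliptic estimate for differences upgrades weak convergence to strong $W^{1,2}_{\rm loc}$ convergence.

The limit is a nonflat anti-self-dual connection of finite energy. One of its three curvature components $F^{(1)},F^{(2)},F^{(3)}$ vanishes. The cubic term in the Bochner formula is a multiple of $\langle F^{(1)},[F^{(2)},F^{(3)}]\rangle$, so it vanishes too. Then $|F|^2$ is subharmonic and integrable on $\mathbb R^4$, hence zero. This is a contradiction.

Since $\mathcal D$ is bounded, it follows that $|\mathcal D(x)|^2\le CE(x)$ almost everywhere. Now (4.4) and interpolation prove (4.7).

Let $\Omega_2^-$ be the part of $\Omega_2$ whose vertical factor is anti-self-dual. The vertical, mixed and horizontal components of $\mathcal D$ control $1-\omega_0$, $\Omega_1$ and $\Omega_2^-$ respectively. So these are $O^*(\varepsilon)$ on $M$ in every $C^k$, and at most $\varepsilon^\gamma$ on the tube.

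**Step 4: the mass formula.** We have
$$|F|^2=(|F^-|^2-|F^+|^2)+\tfrac12\mathfrak t+W,\qquad W=2|F^+|^2-|F_2|^2.$$
Pair the instanton equation with $F^+$ and with $F_2$, and subtract. The terms $\langle F^+,L_2F_2\rangle$ cancel, leaving
$$(1+\omega_0)|F^+|^2-|F_2|^2=-\langle F^+,L_1F_1\rangle+\langle F_2,L_2F^-+L_3F_1+L_4F_2\rangle.$$
By Step 3,
$$W\,\mathrm{vol}=-\mathsf c\wedge\big(\tfrac12\Omega_2^-+\tfrac12\Omega_3+\Omega_4\big)+O(\varepsilon^\gamma\mathfrak t). \tag{4.8}$$

We integrate the right side by parts. Say that an $m$-form monomial has *type* $(a,b)$ if it contains $a$ factors $y^i$ and $b$ factors $dy^i$. The $dy^i$ differ from an orthonormal vertical coframe by $O(|y|)$. Thus the wedge of $\mathsf c$ with a monomial of type $(0,b)$ is:

- $O(|F|\mathcal E^{1/2})$ if $b\ge1$;
- $O(\mathcal E)$ if $b\ge3$, or if $b=2$ and we take a self-dual combination of the $dy^i\wedge dy^j$.

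Consider terms with $a+b\ge3$, multiplied by $\varphi$. After Taylor expansion in $y$, these bounds show that all are negligible except those of types $(0,4)$, $(0,3)$ and $(1,2)$ with coefficients depending only on $x$.

Modulo exact forms, type $(0,4)$ reduces to type $(1,3)$, and type $(0,3)$ reduces to type $(1,2)$.

For type $(1,2)$, note that $d_y$ maps self-dual 2-forms with linear coefficients onto the constant 3-forms. Hence every vertical 2-form with linear coefficients is a self-dual one plus $d_y\beta$, with $\beta$ quadratic. The self-dual part is negligible. The other part reduces modulo exact forms to type $(2,1)$, which is negligible.

All the exact forms used have size $O(|\varphi|)+O^*(1)|y|$. By (3.7) and (3.3), they contribute $O(\int|\varphi|h)$ and a negligible error.

This treats $\Omega_3$, $\Omega_4$, and the part of $\Omega_2^-$ whose coefficients vanish on $M$. The remaining part of $\Omega_2^-$ has coefficients $O^*(\varepsilon)$. Replacing its vertical coframe by the $dy^i$, and integrating by parts once, leaves an integrand $O^*(\varepsilon)\mathcal E$. The exact form used has size $O^*(\varepsilon)$. Both contributions are negligible.

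With Lemma 3.2 we conclude that
$$\int\chi\varphi|F|^2=q_0\int_M\varphi+\tfrac12\int\varphi\operatorname{tr}S+O\Big(\int|\varphi|h\Big)+\text{negligible}.$$
Take $\varphi=\operatorname{div}Z$ and use (4.5) with truncated stationarity. This proves (I3).

**Step 5: (I4).** Normalizing the lift of $v$ causes only negligible errors. Put $\mathfrak t'=\mathfrak t-Q(v,v)$. Write
$$F=F^-+F^++v^\flat\wedge a+F',$$
where $a$ is a vertical 1-form and $|F'|^2\le\mathfrak t'$. We have $\iota_vL(v^\flat\wedge a)=0$. Contracting the equation with $v$, and using (4.1) and Step 3, gives
$$\iota_vF=-\iota_v\mathcal DF^-+O\big(\sqrt{\mathfrak t'}+\varepsilon^\gamma\sqrt{\mathfrak t}\big).$$

The vertical part of $\iota_v\mathcal DF^-$ is $\pm*(v^\flat\wedge\Omega_1\wedge F^-)=\iota_wF^-$, for a tame vertical field $w$. By (4.2),
$$-Q(Y,v)=\langle y,w(x,0)\rangle|F|^2+O\big(|y|^2|F|^2+|y||F|\sqrt{\mathfrak t'}+\varepsilon^\gamma\mathcal E\big).$$
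Since $w(\cdot,0)=O^*(\varepsilon)$ in every $C^k$ and $M$ is centred, the first term has negligible integral. Young's inequality gives (I4). $\square$

## 5. Centring and comparison

**Lemma 5.1.** *A model satisfying (H) can be perturbed by $O^*(\varepsilon)$ in $C^{10}$ to a centred graph that is minimal in the interior and satisfies (H).*

*Proof.* Extend a normal test field $\xi$ to a field $X$, affine in $y$, so that the mixed and vertical blocks of $\mathcal L_Xg$ vanish on $M$. This amounts to prescribing $\nabla_\nu X=-\langle\nabla^\perp\xi,\nu\rangle^\sharp$ for normal vectors $\nu$. By minimality,
$$\operatorname{tr}_{\mathsf H}\nabla X=\langle y,\mathcal J\xi\rangle+O(|y|^2)$$
for a differential operator $\mathcal J$.

On the normal graph of $sw$, the tangential divergence of $X$ is $s\langle w,\mathcal J\xi\rangle+O(s^2)$. Hence $\int\langle w,\mathcal J\xi\rangle$ is the second variation of area, and $\mathcal J$ is the Jacobi operator. Truncated stationarity and (4.4) give
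$$\Big|\int\langle\mathfrak b,\mathcal J\xi\rangle\Big|\le O^*(\varepsilon^2)\|\xi\|_{C^4}.$$
Also $\|\mathfrak b\|_{L^1}=O^*(\varepsilon)$.

For small $R$, the operator $\mathcal J$ has a Dirichlet inverse $\mathcal G$ on the interior of $M$. For a tame cutoff $\zeta$, define the distribution
$$\mathfrak b_1(\xi)=\int\langle\mathfrak b,\mathcal J(\zeta\mathcal G\xi)\rangle.$$
It is $O^*(\varepsilon^2)$ in a fixed negative norm. Where $\zeta=1$, the field $w_0=(\mathfrak b-\mathfrak b_1)/q_0$ solves $\mathcal Jw_0=0$. Interior estimates give $w_0=O^*(\varepsilon)$ in every $C^k$.

The minimal surface equation for a normal graph is $\mathcal Jw=$ terms at least quadratic in $w,\nabla w,\nabla^2w$. The contraction principle in $C^{2,1/2}$ gives a solution $w=w_0+O^*(\varepsilon^2)$ in the interior. Cut off $w$, and let $M'$ be its normal graph. It satisfies (H).

The cutoffs $\chi,\chi'$ of the two graphs differ only where $|F|\le2$, on a set of volume $O^*(\varepsilon^2)$. Their Fermi coordinates are related by
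$$(x',y')=(x,y-w(x))+O^*(\varepsilon)(|y|+\varepsilon).$$
By (4.4) and (4.6), the new first moment is $\mathfrak b-q_0w+O^*(\varepsilon^2)$ in a fixed negative norm. This is $O^*(\varepsilon^2)$. $\square$

Shift $t$ so that the present scale is $t=0$. For $r=Re^{-t}$, put $\widehat V_{z'}(r)=e^{-(m+2)t}V_{z'}(t)$. In present units, this is the infimum over models $M''$ at $(z',t)$ of
$$\int_{B_r(z')\cap\{|F|>e^{2t}\}}\operatorname{dist}(\cdot,M'')^2|F|^2. \tag{5.1}$$

**Lemma 5.2.** *Let $M$ be the centred graph of Lemma 5.1. Suppose $r\ge\sqrt\sigma$ and $B_r(z')\subset B_R$. Up to negligible errors,*
$$h(B_{r-C\sigma}(z'))\le C\,\widehat V_{z'}(r). \tag{5.2}$$
*Suppose in addition that either $z'=z$ and $t\ge\sigma^{1/4}$, or $z'\in B_{R/2}$ is within $2\varepsilon^{1/n}$ of $M$ and $t\ge t_1$, a fixed constant. Then, up to negligible errors,*
$$\widehat V_{z'}(r)\le h(B_{r+\sigma}(z')). \tag{5.3}$$

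*Proof.* For (5.3), $M$ restricts to a model at $(z',t)$. In the first case, rotating to restore $Df(0)=0$ leaves derivative bounds $1+\varepsilon^\gamma$, and rescaling improves them by at least the factor $e^{-t}$. In the second case, the bounds before rescaling are constants.

By (3.2), the set $\{|F|>e^{2t}\}$ lies in $\{|y|\le C\rho/\sigma\}$. Its part where $\chi<1$ contributes at most $C\sigma^{-6}\int\rho^6$, which is negligible. This proves (5.3).

For (5.2), let $E''$ be the value of (5.1) for a competitor $M''$. By (4.4), we may assume $E''\le\varepsilon^{3/2}$. Put $f=\operatorname{dist}(\cdot,M'')^2$.

The part of the tube where $|F|\le e^{2t}$ has energy $O^*(\varepsilon^2)$. Since $f(x,0)\le2f(x,y)+2|y|^2$, estimates (4.4) and (4.6) give
$$\int_{M\cap B_{r-C\sigma}(z')}f\le C\varepsilon^{3/2}.$$
The distance function is Lipschitz. So, after increasing $C$, we have $f\le\varepsilon^\gamma$ on the tube over this set. There $f$ is smooth and tame.

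By interpolation, $\nabla f|_M$ is at most $\varepsilon^\gamma$ in each fixed $C^k$ norm. Thus $TM$ is almost in the kernel of $\nabla^2f$. Since $\nabla^2f$ is almost twice the normal projection of $M''$, its block normal to $M$ is $(2+o(1))\mathrm{Id}$. On the tube it follows that
$$f(x,y)\ge\langle\nabla f(x,0),y\rangle+\tfrac12|y|^2.$$

Integrate against $\chi\varphi|F|^2$, with $\varphi$ a tame cutoff. The linear term is negligible because $M$ is centred. The left side is at most $E''+\varepsilon^\gamma O^*(\varepsilon^2)$. This proves (5.2). $\square$

## 6. Frequency and a three-ball inequality

We now freeze $\gamma$. Let $\varrho$ be the ambient distance from a point $o\in M$, restricted to $M$. Put $\mathbf x=\varrho\nabla\varrho$ and $a=|\nabla\varrho|^2$. Then
$$\nabla\mathbf x=\mathrm{Id}+O(\varrho),\qquad a=1+O(\varrho),\qquad |\nabla a|\le C.$$

Let $\phi$ be a smooth nonincreasing cutoff, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. A dot denotes $r\partial_r$. With $\phi_r=\phi(\varrho/r)$ and $\psi_r=\dot\phi_r\ge0$, define
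$$D=\int\phi_r\operatorname{tr}S,\qquad H=\int\frac{\psi_r}{\varrho^2}\,a\,h,\qquad I=\int\frac{\psi_r}{\varrho^2}J(\mathbf x),\qquad G=\int\frac{\psi_r}{a\varrho^2}S(\mathbf x,\mathbf x).$$
The frequency is $N=D/H$.

**Lemma 6.1.** *Suppose $(h,J,S)$ satisfies (I0)–(I3) with no negligible errors. For $r\le R$ such that $\phi_r$ is compactly supported in the domain,*
$$\int\phi_rh\le Cr^2H.$$
*On intervals where $H>0$,*
$$\big(\log(r^{2-m}H)\big)^{\textstyle\cdot}=2N+O(r),\qquad e^{Cr}(N+r)\ \text{ is nondecreasing}. \tag{6.1}$$
*The constants are independent of $R$ and $\phi$.*

*The same conclusions hold for the measures of §4, with $h$ replaced by $\tilde h=h+\varepsilon^{2+\gamma/2}\mathrm{vol}_M$, provided $\phi$ is tame and $r\ge\sqrt\sigma$.*

*Proof.* Apply (I2) to $\varphi=\int_\varrho^\infty s\phi(s/r)\,ds$, which satisfies $0\le\varphi\le r^2\phi_r$. This gives
$$\int\phi_rJ(\mathbf x)\ge-Cr^2\int\phi_rh.$$
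Then (I1) with $Z=\phi_r\mathbf x$ gives $(m-Cr)\int\phi_rh\le r^2H$.

Next use $\psi_r\varrho^{-2}\mathbf x$ in (I1), $\phi_r$ in (I2), and $\phi_r\mathbf x/a$ in (I3). These give, respectively,
$$\dot H=(m-2+O(r))H+2I,$$
$$D=I+O(r^2H),$$
$$\dot D=(m-2)D+2G+O(rD+r^2H).$$
Consequently
$$\dot N=2\,\frac{GH-I^2}{H^2}+O(rN+r^2). \tag{6.2}$$
By (I0), $I^2\le GH$, and (6.1) follows.

Adding a constant to $h$ preserves (I0)–(I3). For $\tilde h$ we have $H\ge cr^{m-2}\varepsilon^{2+\gamma/2}$, so all negligible errors are absorbed by $r^2H$. To make $\mathbf x/a$ tame, interpolate $a$ to $1$ on $\{\varrho\le\sigma\}$. This does not affect the estimates. $\square$

Return to the sequence of Theorem B. Fix a nonprincipal ultrafilter on the indices $j$. From now on, $V_z(t)$ denotes the ultralimit of the excesses (3.1) of the $A_j$, and
$$u_z(t)=-\log V_z(t).$$
For $z\in\Sigma$, a fixed scale and fixed $\varepsilon$, the lower bound in (H) holds for all large $j$. Scales $t$ are always taken large.

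**Proposition 6.2.** *There are $\alpha=\alpha(n)\in(0,\frac1{10})$, a constant $C_1$ independent of $R$, and constants $C,U_0$ depending on $R$, with the following property.*

*Let $z\in\Sigma$ and $U\ge U_0$. Let $t_\pm=t\pm s_\pm$, where $U^{-2}\le s_\pm\le U^{4/5}$. Let $\ell$ be an affine function of slope $p$ with $|\ell-U|\le\alpha U$ on $[t_-,t_+]$. If $u_z(t_\pm)\ge\ell(t_\pm)$, then*
$$u_z(t)\ge\ell(t)-C\log(2+|p|+1/s_-)-C_1R|p|\min(1,s_-+s_+). \tag{6.3}$$

*Proof.* It suffices to prove this uniformly for the individual $A_j$, allowing a loss of $1$ in the endpoint hypotheses. Normalize $t_-=0$ and put $\varepsilon^2=e^{-\ell(0)}$. Choose a model satisfying (H), and centre it. All radii used below exceed $\sqrt\sigma$.

Apply Lemma 6.1 to $\tilde h$, with $o$ the point nearest $z$ and with $\phi=1$ on $[0,1-\sigma]$. Put
$$f(t')=-\log(r^{-m}H(r)),\qquad r=Re^{-t'}.$$
Choose $\alpha$ so that $(1+\alpha)/(1-\alpha)<1+\gamma/4$. Then $r^{-m-2}\varepsilon^{2+\gamma/2}\le e^{-\ell}$ throughout the interval.

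Let $s_0=\frac14(2+|p|+1/s_-)^{-1}$, so that $s_0\ge U^{-4}$. By (5.2) and
$$\int_{r_1}^{r_2}r^2H\,\frac{dr}r\le C\tilde h(B_{r_2}(o)),$$
there are $t'_\pm\in[t_\pm+s_0,t_\pm+2s_0]$ with
$$f(t'_\pm)\ge\ell(t'_\pm)-C\log(1/s_0).$$

Define a new variable by $d\tau=e^{-Cr}dt'$, with $C$ as in (6.1). By (6.1), $f$ differs by a bounded amount from a concave function of $\tau$. The oscillation of $\tau-t'$ on $[t'_-,t'_+]$ is at most $C_1R\min(1,s_-+s_+)$, with $C_1$ independent of $R$. Hence $f$ satisfies the lower bound (6.3) on this interval.

Finally, (5.3) and $\int\phi_r\tilde h\le Cr^2H$ give $u_z(t)\ge f(t-\sigma^{1/4})-C$. Since $|p|\sigma^{1/4}\le1$, the proof is complete. $\square$

## 7. Growth of the excess

Proposition 6.2 says that $u_z$ is approximately concave where it is large. We absorb the errors by composing with the concave functions
$$\Phi_\eta(u)=\eta u+2\sqrt{\eta u}-1/u,\qquad 0<\eta\le1.$$
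For $u\ge1$,
$$\max(\eta,u^{-2})\le\Phi_\eta'\le3,\qquad \frac1{2(1+\sqrt{\eta u})}\le-\frac{u\Phi_\eta''}{\Phi_\eta'}\le2. \tag{7.1}$$

**Lemma 7.1 (minimum principle).** *For small enough $R$ there are constants $U_1,L_0$, independent of $\eta$, with the following property. Let $z\in\Sigma$, and suppose $U_1\le u_z<\infty$ on $[a,b]$, where $b-a\ge2L_0$. Then, for either sign, $\Psi(t)=\Phi_\eta(u_z(t))\pm t$ satisfies*
$$\inf_{[a,a+L_0]\cup[b-L_0,b]}\Psi<\inf_{[a,b]}\Psi+L_0.$$

*Proof.* Suppose not. Define $\psi$ by $\Phi_\eta(\psi(t))\pm t=\inf_{[a,b]}\Psi$. Then $\psi$ is convex and $u_z\ge\psi$. Choose $t$ with $u_z(t)\le\psi(t)+1$. If $L_0>3$, this point lies outside the two end intervals. Put
$$U=\psi(t),\qquad p=|\psi'(t)|=1/\Phi_\eta'(U)\in[\tfrac13,U^2],\qquad s=\min\Big(\frac{\alpha U}{3p},\,U^{4/5}\Big).$$
By (7.1), on $[t-s,t+s]$ we have $|\psi-U|\le\frac23\alpha U$ and $p/2\le|\psi'|\le2p$. Also
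$$\psi''\ge\frac{cp^2}{U(1+\sqrt{\eta U})},$$
with $c>0$ absolute.

**Case 1: $[t-s,t+s]\subset[a,b]$.** Apply Proposition 6.2 to the chord $\ell$ of $\psi$.

Suppose first that $s=\alpha U/3p$. The gain $\ell(t)-U$ is then at least
$$\frac{c\alpha^2U}{1+\sqrt{\eta U}}\ge\tfrac12c\alpha^2\sqrt U.$$
Since $s\ge\frac\alpha3\sqrt{\eta U}$, the last error in (6.3) is at most an absolute multiple of $C_1RU/(1+\sqrt{\eta U})$. **We now fix $R$** so that this is at most half the gain. The other error is $O(\log U)$.

If instead $s=U^{4/5}$, the gain is at least $cp^2U^{1/10}$, and the errors are $O(p)$.

In both situations $u_z(t)>U+1$ when $U_1$ is large, a contradiction.

**Case 2: $t$ is within $s$ of an endpoint.** Then $s\ge L_0$. At the nearer endpoint, concavity of $\Phi_\eta$ gives $u_z\ge\psi+L_0p/2$.

Take the chord of $\psi$ on $[t-s,t+s]\cap[a,b]$, and raise its value at that endpoint by $L_0p/2$. The resulting affine function satisfies the hypotheses of Proposition 6.2 and has slope at most $3p$ in absolute value. Its value at $t$ is at least $U+L_0p/4$. The errors in (6.3) are $O(p)$. For large $L_0$ we again get $u_z(t)>U+1$, a contradiction. $\square$

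For the rest of this section, $K\subset\Sigma$ is compact, $\Theta|_K$ is continuous, and $u_z$ is finite for all $z\in K$.

**Lemma 7.2.** *For every $U$ there is $U'$ with the following property. For each fixed $s$, all sufficiently large $t$, and all $z\in K$,*
$$u_z(t)\ge U'\quad\Longrightarrow\quad u_z\ge U\ \text{ on }[t-s,t+s].$$

*Proof.* Suppose this fails for some $U$. For every $U'$, Lemma 2.2 then gives a homogeneous measure $\mu_\infty$ and a $C^2$ graph $M$ with two properties. First, for every $m$-plane $P$ through the origin,
$$\int_{B_R}\operatorname{dist}(\cdot,P)^2d\mu_\infty\ge e^{-U}.$$
Here we use homogeneity and the fact that planes are limits of models. Second, for all $\varphi\in C_c(B_R)$ with $0\le\varphi\le1$,
$$\int\varphi\operatorname{dist}(\cdot,M)^2\,d(\mu_\infty-\mathrm{vol})\le e^{-U'}.$$

Let $U'\to\infty$. We obtain a homogeneous measure with the first property that is bounded by Lebesgue measure on $B_R$ outside a $C^1$ graph.

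Small dilates of a closed ball miss this graph, provided the ball misses its tangent plane at the origin. If the graph misses the origin, no proviso is needed. Since $m<n$, homogeneity forces such balls to have measure zero. So the measure is supported in a plane, contradicting the first property. $\square$

**Lemma 7.3.**

*(a) Let $z\in K$, $T_i\to\infty$ and $u_z(T_i)\to\infty$. Then there are $t_i\in[T_i+1,T_i+L_0+1]$ such that $u_z(t_i)-u_z(T_i)$ is bounded above.*

*(b) Let $z_i\in K$, $a_i\to\infty$ and $u_{z_i}(a_i)\to\infty$. For each fixed $s\ge0$ and all large $i$,*
$$u_{z_i}(a_i+s)\ge\inf_{[a_i,a_i+L_0]}u_{z_i}-s-L_0.$$

*Proof.* Let $U'\ge1$ correspond to $U=U_1$ in Lemma 7.2.

(a) Fix a large $t_*$. Set
$$a=1+\sup\big(\{t_*\}\cup\{t\in[t_*,T_i]:u_z(t)<U_1\}\big),\qquad b=T_i+L_0+1.$$
By Lemma 7.2, $T_i-a\to\infty$ and $u_z\ge U_1$ on $[a,b]$ for large $i$.

There is $U''\ge1$, independent of $i$, with $u_z(a+2L_0+5)\le U''$. If $a=t_*+1$, this holds because $u_z$ is finite. Otherwise it follows from the contrapositive of Lemma 7.2.

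Take $\eta=1/U''$ and $\Psi=\Phi_\eta(u_z)-t$. On $[a,a+L_0]$ we have $\Psi\ge-1-a-L_0$, whereas
$$\Psi(a+2L_0+5)\le-2-a-2L_0.$$
Lemma 7.1 must therefore give $t_i\in[b-L_0,b]$ with $\Psi(t_i)<\Psi(T_i)+L_0$. Since $\Phi_\eta'\ge\eta$,
$$u_z(t_i)\le u_z(T_i)+(2L_0+1)/\eta.$$

(b) Take $\Psi=\Phi_1(u_{z_i})+t$. If $u_{z_i}\ge U_1$ on $[a_i,\infty)$, choose $b$ very large. Otherwise let
$$b=\inf\{t>a_i:u_{z_i}(t)<U_1\}-1.$$
In this second case, Lemma 7.2 gives $b-a_i\to\infty$. It also gives $u_{z_i}(b-L')\le U'$ for $L'=\Phi_1(U')+2L_0+2$ and large $i$.

In either case,
$$\inf_{[b-L_0,b]}\Psi\ge\inf_{[a_i,b]}\Psi+L_0.$$
Lemma 7.1 therefore gives $\inf_{[a_i,a_i+L_0]}\Psi<\Psi(a_i+s)+L_0$. Since $\Phi_1'\ge1$, the claim follows. $\square$

## 8. Proof of the theorems

Let $\mathcal Z$ be the set of points of $\Sigma$ having no neighbourhood in which conclusions 1–3 of Theorem B hold with empty exceptional set. It is closed.

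### Step 1: $u_z$ is finite on $\mathcal Z$

Suppose $z\in\Sigma$ and $V_z(t)=0$ at some scale. Then (H) holds along a subsequence of the $A_j$ with $\varepsilon\to0$. The models subconverge to a graph $M$ that is smooth and minimal in $B_R$.

By Lemma 3.1, $|F_A|\le2$ on $B_R\setminus M$. By (4.6), $\nu=q_0\mathcal H^m\llcorner M$ in $B_R$, with $q_0$ a positive integer multiple of $8\pi^2$. By (4.7), $\Omega|_M$ is the volume form.

Since $F_A$ is bounded, cutting off near $M$ shows that $A$ is stationary in $B_R$. Small-energy regularity then extends it smoothly. Hence $z\notin\mathcal Z$.

### Step 2: selecting scales

Suppose the dimension bound for $\mathcal Z$ fails. Choose $d\ge0$ with $d>m-2$ and $\mathcal H^d(\mathcal Z)>0$.

We use the following standard selection principle twice. Let a finite Borel function be given on a closed set of positive $\mathcal H^d$ measure. Then there are a compact subset $K$ on which the function is continuous, a point $z\in K$, and radii $r_i\to0$, such that the unit-size rescalings of $K\cap\bar B_{r_i}(z)$ converge to a set of positive $\mathcal H^d$ measure. This follows from the existence of compact subsets of finite positive measure, Lusin's theorem, the upper density theorem for $\mathcal H^d_\infty$, and upper semicontinuity of $\mathcal H^d_\infty$ under Hausdorff convergence [Ma, Si]. Since $d>m-2$, the limit set spans at least $m-1$ dimensions.

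Apply this to $\Theta$ on $\mathcal Z$, and define $T_i$ by $r_i=\frac14Re^{-T_i}$. At the scales $T_i$ we obtain a limit set $K_\infty\subset\bar B_{R/4}$ with $\mathcal H^d(K_\infty)>0$. By Lemma 2.2, the rescaled measures subconverge to a multiple of a plane. Therefore
$$0<\varepsilon_i^2:=V_z(T_i)\longrightarrow0.$$

### Step 3: a nonzero limit that vanishes on $K_\infty$

For each $i$, and for $j$ in a set of the ultrafilter, choose a nearly optimal model and centre it. Consider the triples $\varepsilon_i^{-2}(h,J,S)$.

The masses of the first component are bounded by (5.2). The masses of the other two are locally bounded by (I0)–(I2). Take the ultralimit in $j$, and then a subsequential limit in $i$.

We obtain a smooth minimal graph $M_\infty$ through the origin in the Euclidean ball $B_R$. It carries measures $(h,J,S)$ satisfying (I0)–(I4) with no negligible errors. By Lemma 7.3(a) and (5.3), $h\ne0$.

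By (6.1), if $H$ is positive at one radius, then the frequency stays bounded and $H$ stays positive at all smaller radii. This holds about every centre. Thus $\operatorname{spt}h$ is open as well as closed, and $h$ has full support.

Let $x\in K_\infty$ be the limit of rescaled points $z_i\in K$. By the remark after (H), $x\in M_\infty$, and (5.3) applies at $z_i$. It gives
$$u_{z_i}(T_i+t)\ge u_z(T_i)-C\qquad(t_1\le t\le t_1+L_0).$$
Lemma 7.3(b) then gives $V_{z_i}(T_i+t)\le Ce^t\varepsilon_i^2$ for each fixed $t\ge t_1$ and all large $i$. By (5.2), for small $r$,
$$h(B_r(x))\le Cr^{m+1}\qquad(x\in K_\infty). \tag{8.1}$$

Fix a cutoff $\phi$, and let $N_x(r)$ be the frequency about $x$. By (6.1), the limit $N_x(0+)$ exists and is finite. By (8.1), $N_x(0+)\ge\frac12$ on $K_\infty$.

### Step 4: dimension reduction

Apply the selection principle to $x\mapsto N_x(0+)$ on $K_\infty$. Blow up $(h,J,S)$ at the selected point and scales, normalizing $H(1)=1$. Let $N_0\ge\frac12$ be the limiting frequency at that point.

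Lemma 6.1 gives local mass bounds, so a subsequence converges to a nonzero triple on $\mathbb R^m$. The lower-order terms scale away. Thus the limit satisfies (I0), and (I1)–(I3) with zero right-hand sides. Applying (I4) with $\delta$ divided by the blow-up radius shows that it also satisfies
$$|J(v)|\le\delta h+C\delta^{-1}\big(\operatorname{tr}S-S(v,v)\big) \tag{8.2}$$
for all unit vectors $v$ and all $\delta>0$. As before, $h$ has full support.

The function $N_x(0+)$ is continuous on the selected set, and $N_x(r)$ is continuous in $x$ for fixed $r$. With (6.1), this shows that the limit has constant frequency $N_0$ about every point of the limit set. Choose $m$ affinely independent such points $a_0,\dots,a_{m-1}$.

About each $a_k$, equation (6.2) now holds without error. It gives $GH=I^2$, and we also have $I=D=N_0H$. So at every radius
$$G-2N_0I+N_0^2H=0.$$
Take densities with respect to $h+\operatorname{tr}S$. At almost every $x\notin\{a_0,\dots,a_{m-1}\}$, the nonnegative quadratic form (I0) then has each vector $(N_0,x-a_k)$ in its kernel.

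Subtracting, its kernel contains $(0,v)$ for all $v$ in the hyperplane $P'$ spanned by the $a_k-a_0$. Therefore $J(v)=0$ and $S(v,v)=0$ for $v\in P'$.

For the unit normal $v$ of $P'$, we get $\operatorname{tr}S-S(v,v)=0$. Letting $\delta\to0$ in (8.2) gives $J(v)=0$ as well. Hence
$$N_0h=J(x-a_0)=0$$
away from finitely many points. This contradicts the full support of $h$. Thus $\dim_{\mathcal H}\mathcal Z\le m-2=n-6$.

### Step 5: conclusion

We have $\mu(B_r)\le Cr^m$ and $\mathcal H^{m-1}(\mathcal Z)=0$. In particular $\mu(\mathcal Z)=0$, which completes assertions 1–3.

Cover a compact part of $\mathcal Z$ by balls with $\sum r_k^{m-1}$ arbitrarily small. This gives cutoffs $\zeta$ vanishing near that part, with
$$\int\big(|1-\zeta|+|\nabla\zeta|\big)\,d\mu\to0.$$
Stationarity of $A$, closedness of $\operatorname{tr}(F_A\wedge F_A)$, and closedness of $k[\Sigma\setminus\mathcal Z]$ all hold off $\mathcal Z$. These cutoffs extend them across $\mathcal Z$. This proves Theorem B.

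For Theorem A, take the constant sequence $A_j=A$. Then $\nu=0$, so assertion 3 forces $\operatorname{Sing}A=\Sigma=\mathcal Z$. $\blacksquare$
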